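# Crystallization for Lennard-Jones and Morse potentials in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the zero-temperature crystallization conjecture in $\mathbb R^8$ for every Lennard-Jones potential $Ar^{-p}-Br^{-q}$ with $p>q>8$ and every Morse potential with positive integral. Both for free particles and at every prescribed density, the ground state energy per particle is that of a scaled $E_8$ lattice, and minimizers converge locally to that lattice. The proof rests on a new monotonicity property of the theta function of an arbitrary point set. It uses no numerical computation.

## 1. Introduction

For a pair potential $V$ and a finite set $X\subset\mathbb R^d$, put
$$\mathcal E(X)=\frac12\sum_{x\ne y\in X}V(|x-y|).$$
The crystallization conjecture [BL, §2] asserts that $N$-point minimizers become periodic as $N\to\infty$. Its model case is the Lennard-Jones family $Ar^{-p}-Br^{-q}$, with $A,B>0$ and $p>q>d$. For $q\le d$ the energy per particle is unbounded below.

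### Previous results

- For $d=1$, Lennard-Jones crystallization is due to Ventevogel–Nijboer and Gardner–Radin; see [BL].
- For $d=2$, Heitmann and Radin [HR] treated sticky disks. Theil [T] treated potentials resembling Lennard-Jones, under restrictive hypotheses on the well. For $d=3$, Flatley and Theil [FT] need an additional three-body term.
- For $d=8,24$, following Viazovska [V], Cohn, Kumar, Miller, Radchenko and Viazovska [CKMRV] proved that $E_8$ and the Leech lattice are optimal at fixed density for completely monotone functions of $r^2$. Cohen, Cohn and Viazovska [CCV] proved uniqueness among isometry-invariant point processes. The planar analogue of [CKMRV] was recently proved by OpenAI; see [FP]. All these potentials are purely repulsive.
- With competitors restricted to lattices, Luo and Wei [LW] solved the planar Lennard-Jones problem, and Bétermin and Petrache [BP] studied large exponents in general dimension.

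To my knowledge, the conjecture was not known for any Lennard-Jones or Morse potential in any dimension $d\ge3$.

### New results

From now on $d=8$. The lattice $E_8$ has covolume $1$ and minimal distance $\sqrt2$. Call $V$ **admissible** if
$$V(r)=\int_0^\infty e^{-\pi tr^2}\,d\mu(t),\qquad \mu=\mu_+-\mu_-,$$
where $\mu_\pm$ are nonzero, mutually singular positive measures such that:

1. for some $t_0>0$, $\mu_-$ is carried by $(0,t_0]$ and $\mu_+$ by $[t_0,\infty)$;
2. $\int t^{-4}d\mu_-<\infty$, and $\int e^{-\varepsilon t}d\mu_+<\infty$ for all $\varepsilon>0$;
3. $\int_{\mathbb R^8}V(|x|)\,dx=\int t^{-4}d\mu$ lies in $(0,+\infty]$.

The functions $r^{-p}$ and $e^{-ar}$ have representing densities proportional to $t^{p/2-1}$ and $t^{-3/2}e^{-a^2/(4\pi t)}$. Hence all Lennard-Jones potentials with $p>q>8$ are admissible. So are the Morse potentials $Ae^{-ar}-Be^{-br}$ with $a>b>0$ and $Aa^{-8}>Bb^{-8}>0$. Put
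$$e(\ell)=\frac12\sum_{v\in E_8\setminus\{0\}}V(\ell|v|).$$

A sequence of $N$-point sets $X_N$ **crystallizes on** $\ell E_8$ if the following holds. For every neighbourhood $\mathcal U$ of $\{\sum_{v\in\ell E_8}\delta_{Ov}:O\in O(8)\}$ in the vague topology, all but $o(N)$ points $x\in X_N$ satisfy $\sum_{y\in X_N}\delta_{y-x}\in\mathcal U$. This implies the formulation in [BL, §2.1].

**Theorem 1.** *Let $V$ be admissible. Then $e$ has a unique minimum point $\ell_*$.*

*(a) Every finite $X\subset\mathbb R^8$ satisfies $\mathcal E(X)\ge|X|\,e(\ell_*)$, and $\inf_{|X|=N}\mathcal E(X)/N\to e(\ell_*)$. Every sequence with $\mathcal E(X_N)/N\to e(\ell_*)$ crystallizes on $\ell_*E_8$.*

*(b) Let $\rho>0$ and $\ell=\min(\ell_*,\rho^{-1/8})$. The infimum of $\mathcal E(X)/N$ over $N$-point subsets of a cube of volume $N/\rho$ tends to $e(\ell)$. Every sequence of such sets with $\mathcal E(X_N)/N\to e(\ell)$ crystallizes on $\ell E_8$.*

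For example, let $V=r^{-p}/p-r^{-q}/q$ and $Z_s=240\cdot2^{-s/2}\zeta(s/2)\zeta(s/2-3)$. Then
$$\ell_*^{\,p-q}=\frac{Z_p}{Z_q},\qquad e(\ell_*)=-\frac{p-q}{2pq}\left(\frac{Z_q^{\,p}}{Z_p^{\,q}}\right)^{1/(p-q)}.$$

Theorem 1 comes from a statement about Gaussians. Define
$$\theta(t)=\sum_{v\in E_8}e^{-\pi t|v|^2},\qquad P(t)=-\frac t4\theta'(t),\qquad \Theta_X(t)=\frac1{|X|}\sum_{x,y\in X}e^{-\pi t|x-y|^2}.$$
Then $P>0$ on $(0,\infty)$, and $P(t)\sim120\pi te^{-2\pi t}$ as $t\to\infty$.

**Theorem 2.** *For every finite nonempty $X\subset\mathbb R^8$, the function*
$$\Gamma_X(t)=\frac{\Theta_X(t)-\theta(t)}{P(t)}$$
*is nondecreasing on $(0,\infty)$ and is at least $-1$.*

**Corollary 3.** *If all distances in $X$ are at least $\sqrt2$, then for every completely monotone $f$,*
$$\frac1{|X|}\sum_{x\ne y\in X}f(|x-y|^2)\le\sum_{v\in E_8\setminus\{0\}}f(|v|^2).$$

Indeed, in this case $\Theta_X-\theta=O(e^{-2\pi t})$, so $\Gamma_X(\infty)=0$ and $\Theta_X\le\theta$. Bernstein's theorem finishes the proof.

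### The idea

Boyvalenkov, Dragnev, Hardin, Saff and Stoyanova [BDHSS] bound the energy of a separated spherical code *from above*. They take a Hermite interpolant of the potential and subtract the smallest multiple of Levenshtein's packing polynomial that makes the nonconstant Gegenbauer coefficients nonpositive. An attractive term in the energy calls for exactly such an upper bound.

Let $F_t$ be the Fourier–Hermite interpolant of $e^{-\pi t|x|^2}$ defined below. Our counterpart of their polynomial is
$$F_t-\frac{P(t)}{P(s)}F_s,\qquad t<s.$$
As $s\to\infty$, $F_s/P(s)$ tends to Viazovska's packing function, which gives Corollary 3, the Euclidean analogue of their bound. For finite $s$, a soft repulsion replaces their separation hypothesis.

The main work is to prove that this function has the required signs. We turn the functional equations of [CKMRV] into a Poisson equation for a monotone Markov operator and apply maximum principles. The computer-assisted inequalities of [CKMRV] are not used, so the argument also gives a new proof of the sign conditions behind the universal optimality of $E_8$. Dimensions other than $8$, including $24$, are not settled here.

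## 2. The interpolants

Write $\hat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$. We use the following result.

**Interpolation theorem** [CKMRV, Theorems 1.7 and 1.9]. *The map*
$$f\mapsto\big(f(\sqrt{2n}),f'(\sqrt{2n}),\hat f(\sqrt{2n}),\hat f{}'(\sqrt{2n})\big)_{n\ge1}$$
*is an isomorphism from the radial Schwartz functions on $\mathbb R^8$ onto the quadruples of rapidly decreasing sequences. There are radial Schwartz functions $a_n,b_n$ such that its inverse sends $(\alpha_n,\beta_n,\tilde\alpha_n,\tilde\beta_n)$ to*
$$\sum_n(\alpha_na_n+\beta_nb_n+\tilde\alpha_n\hat a_n+\tilde\beta_n\hat b_n),$$
*with absolute convergence at every point.*

In particular, for fixed $x$ the values of $a_n,b_n,\hat a_n,\hat b_n$ grow at most polynomially in $n$. For $\operatorname{Re}t>0$ put, as in [CKMRV],
$$F_t=\sum_{n\ge1}e^{-2\pi nt}\big(a_n-2\pi t\sqrt{2n}\,b_n\big),\qquad H_x(t)=\hat F_t(x).$$
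At each radius $\sqrt{2n}$, $F_t$ has the same value and derivative as $e^{-\pi t|x|^2}$, while $\hat F_t$ and its derivative vanish. By uniqueness, $F_t$ and $\hat F_t$ are real for real $t$.

For any function $H$, write
$$H^*(t)=t^{-4}H(1/t),\qquad \mathcal AH(t)=\tfrac12\big(H(t+i)+H(t-i)\big).$$
Applying the interpolation theorem to the Gaussian gives
$$H_x^*(t)=e^{-\pi t|x|^2}-F_t(x).\tag{1}$$
Since $\mathcal A$ fixes $e^{-2\pi nt}$ and $te^{-2\pi nt}$,
$$\mathcal AH_x=H_x,\qquad \mathcal AH_x^*=H_x^*-2\sin^2(\pi|x|^2/2)\,e^{-\pi t|x|^2}.\tag{2}$$

Poisson summation gives $\sum_{v\in E_8}F_t(\ell v)=\ell^{-8}\sum_{v\in E_8}\hat F_t(v/\ell)$. Its value and derivative at $\ell=1$ give $F_t(0)+\theta(t)-1=\hat F_t(0)$ and $2t\theta'(t)=-8\hat F_t(0)$. Hence
$$H_0=P,\qquad P^*=\theta-P.\tag{3}$$

**Proposition 4.** *For $x\ne0$, both $H_x/P$ and $H_x^*/P$ are nonnegative and nondecreasing on $(0,\infty)$.*

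This implies Theorem 2, because (1), (3) and Fourier inversion give, with $N=|X|$,
$$\Gamma_X(t)+1=\frac1N\sum_{x\ne y}\frac{H^*_{x-y}(t)}{P(t)}+\frac1N\int\frac{H_\xi(t)}{P(t)}\Big|\sum_{x\in X}e^{2\pi i\langle x,\xi\rangle}\Big|^2d\xi.\tag{4}$$
Sections 3–5 prove Proposition 4.

## 3. An integral equation

Let $\vartheta(t)=(\sum_{n\in\mathbb Z}e^{-\pi n^2t})^8$, and let $\lambda(t)=16e^{-\pi t}-128e^{-2\pi t}+\cdots$ be the modular lambda function at $it$. Put $J=\mathbb R\setminus[0,1]$.

We recall some classical facts. The function $\lambda$ maps
$$\mathcal D=\{\operatorname{Re}t>0,\ |\operatorname{Im}t|<1,\ |t\pm i/2|>1/2\}$$
conformally onto $\Omega=\mathbb C\setminus\overline J$, and maps $(0,\infty)$ decreasingly onto $(0,1)$. Moreover,
$$\lambda(1/t)=1-\lambda(t),\quad \lambda(t\pm i)=\frac{\lambda(t)}{\lambda(t)-1},\quad \vartheta^*=\vartheta,\quad \vartheta(t\pm i)=(1-\lambda(t))^2\vartheta(t).$$
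The ray $\operatorname{Im}t=-1$ corresponds to the upper side of the negative axis. As $\lambda\to\infty$ in $\Omega$, we have $t\to\pm i$, and the transformation laws give
$$\operatorname{Re}t\asymp1/\log|\lambda|,\qquad |\vartheta|\asymp|\lambda|^{-2}\log^4|\lambda|.\tag{5}$$

Using principal branches on $\Omega$, set
$$W=\vartheta\,\lambda^{5/2}(1-\lambda)^{1/2},\qquad\text{so that}\qquad W^*=\vartheta\,\lambda^{1/2}(1-\lambda)^{5/2}.$$
Holomorphic functions $H$ on $\mathcal D$ correspond to holomorphic functions $\Phi$ on $\Omega$ by
$$H=W\,\Phi(\lambda),\qquad\text{equivalently}\qquad H^*=W^*\,\Phi(1-\lambda).\tag{6}$$

For $s>0$ and $y=\lambda(s)$, the boundary values of the weights are
$$W(s\mp i)=\pm i(1-y)^{-3/2}W(s),\qquad W^*(s\mp i)=\pm i(1-y)^{-7/2}W^*(s).$$
So wherever boundary values exist, the normalized jump
$$j(u)=\operatorname{sgn}(u)\,\frac{\Phi(u+i0)-\Phi(u-i0)}{2\pi i}$$
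satisfies
$$j\Big(\frac{-y}{1-y}\Big)=\frac{(1-y)^{3/2}}\pi\,\frac{\mathcal AH(s)}{W(s)},\qquad j\Big(\frac1{1-y}\Big)=\frac{(1-y)^{7/2}}\pi\,\frac{\mathcal AH^*(s)}{W^*(s)}.\tag{7}$$

For a function $\Phi$ on $(0,1)$, define $R\Phi$ on $J$ by
$$R\Phi\Big(\frac{-y}{1-y}\Big)=\frac{(1-y)^{3/2}}\pi\Phi(y),\qquad R\Phi\Big(\frac1y\Big)=\frac{y^{7/2}}\pi\Phi(y)\qquad(0<y<1).$$
By (6) and (7), the equation $j=R\Phi$ means $\mathcal AH=H$ on the left half of $J$ and $\mathcal AH^*=H^*$ on the right half. For $0<z<1$ put
$$K\Phi(z)=\int_J\frac{R\Phi(u)}{|z-u|}\,du=\frac1\pi\int_0^1\kappa(z,y)\Phi(y)\,dy,$$
where
$$\kappa(z,y)=\frac{(1-y)^{1/2}}{z+y-zy}+\frac{y^{5/2}}{1-zy}.$$

**Lemma 5.** *Let $\Phi_x$ correspond to $H_x$ under (6). Then on $(0,1)$,*
$$\Phi_x(z)=K\Phi_x(z)-\int_1^\infty\frac{m_x(\nu)}{\nu-z}\,d\nu,$$
*where $m_x\equiv0$ if $|x|^2\in2\mathbb Z$, and $m_x>0$ otherwise.*

*Proof.* As $t\to\infty$ in $\mathcal D$, we have $H_x=O(|te^{-2\pi t}|)$ and $H_x^*=O(1)$. So $\Phi_x=O(|z|^{-1/2}\log(1/|z|))$ near $0$, and $\Phi_x=O(|1-z|^{-1/2})$ near $1$.

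Near $t=\pm i$, polynomial growth of the coefficients gives $H_x=O((\operatorname{Re}t)^{-C})$. By (5), $\Phi_x=O(|z|^{-1}\log^C|z|)$ near $\infty$.

Cauchy's formula on $\Omega$ therefore gives $\Phi_x(z)=\int_J j(u)|z-u|^{-1}du$ for $0<z<1$. Now insert (2) into (7). ∎

Let $\phi=\Phi_0$, which corresponds to $P$. Then $\phi>0$ and $K\phi=\phi$ on $(0,1)$. By (3),
$$\phi(z)\asymp z^{-1/2}\log(1/z)\quad(z\to0),\qquad \phi(z)\sim(1-z)^{-1/2}\quad(z\to1).\tag{8}$$
Thus $Mh=K(\phi h)/\phi$ is a Markov operator on $(0,1)$ with a strictly positive transition density. It obeys the **maximum principle**: if $h$ is continuous on $[0,1]$ and $h\le Mh$, then $h$ attains its maximum at an endpoint. Indeed, an interior maximum forces $h$ to be constant.

For $\nu\in J$ put
$$\sigma_\nu(z)=\frac1{|z-\nu|\,\phi(z)}.$$
The function $h_x=\Phi_x/\phi$ is bounded, satisfies $h_x(\lambda(t))=H_x(t)/P(t)$, and solves
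$$h_x=Mh_x-\int_1^\infty\sigma_\nu\,m_x(\nu)\,d\nu.\tag{9}$$

**Lemma 6.** *For $0<z_1<z_2<1$ there are random variables $Y_1\le Y_2$ in $(0,1)$ with $Mh(z_i)=\mathbb E\,h(Y_i)$ for all bounded measurable $h$.*

*Proof.* Let $\kappa_1,\kappa_2$ be the two terms of $\kappa$. Then
$$\partial_z\log\kappa=\frac{\kappa_1}\kappa\cdot\frac{-(1-y)}{z+y-zy}+\frac{\kappa_2}\kappa\cdot\frac y{1-zy}.$$
This is a weighted mean of a negative and a positive quantity, both increasing in $y$. The ratio $\kappa_2/\kappa_1$ also increases in $y$. Hence $\partial_z\log\kappa$ increases in $y$, and so does $\kappa(z_2,y)/\kappa(z_1,y)$.

The two transition densities therefore cross once, so their distribution functions are ordered. Take the quantile coupling. ∎

## 4. Bounded solutions

**Lemma 7.** *Let $h$ be real, bounded and measurable, with $h=Mh-c\sigma_\nu$ for some $c\in\mathbb R$ and $\nu\in J$.*

*(i) $h$ extends continuously to $[0,1]$.*

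*(ii) If $h(1)=0$, then $\phi(z)h(z)=O\big((1-z)^{3/2}\log\frac1{1-z}\big)$ as $z\to1$.*

*(iii) If $c=0$, then $h$ is constant.*

*Proof.* The function $\Phi=\phi h$ satisfies
$$\Phi(z)=\int_J\frac{d\omega(u)}{u-z},\qquad d\omega=\operatorname{sgn}(u)\big(R\Phi(u)\,du-c\,\delta_\nu\big),\tag{10}$$
and $|R\Phi(u)|\le C\operatorname{dist}(u,\{0,1\})^{-3/4}$ by (8). So $\Phi$ extends holomorphically to $\Omega$. Let $H$ correspond to it under (6).

Since $\Phi$ is real analytic on $(0,1)$, the density $R\Phi$ is real analytic on $J$. By Plemelj's formula, $\Phi$ has continuous boundary values on $J\setminus\{\nu\}$, with $j=R\Phi$. By (7), $\mathcal AH(s)=H(s)$ and $\mathcal AH^*(s)=H^*(s)$ for all large real $s$.

For $u<0$ we have $|z-u|\ge(|z|+|u|)\cos(\frac12\arg z)$. Hence $|\Phi(z)|\le C|z|^{-3/4}/\cos(\frac12\arg z)$ near $0$, and the same bound holds for $\Phi(1-z)$. For large $\operatorname{Re}t$ and $|\operatorname{Im}t|<1$, this gives
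$$|H(t)|\le\frac{Ce^{-7\pi\operatorname{Re}t/4}}{1-|\operatorname{Im}t|},\qquad |H^*(t)|\le\frac{Ce^{\pi\operatorname{Re}t/4}}{1-|\operatorname{Im}t|}.\tag{11}$$

Let $G$ be $H$ or $H^*$. For $0\le\operatorname{Im}t\le1$ and large $\operatorname{Re}t$, put
$$B(t)=G(t)-G(t-i),\qquad A(t)=G(t)+itB(t).$$
The relation $\mathcal AG(s)=G(s)$ gives $B(s+i)=B(s)$ and $A(s+i)=A(s)$. By Morera's theorem, $A$ and $B$ extend to $i$-periodic holomorphic functions on a right half-plane. They are therefore Laurent series in $e^{-2\pi t}$.

They obey the corresponding bound in (11), with an extra factor $1+\operatorname{Re}t$ and with denominator $\operatorname{dist}(\operatorname{Im}t,\mathbb Z)$. The logarithm of this denominator is locally integrable. So the sub-mean-value inequality for $\log|A|$ and $\log|B|$ on unit discs removes it.

Consequently the Laurent series contain only positive powers when $G=H$, and only nonnegative powers when $G=H^*$. Since $G=A-itB$, we obtain, as $t\to+\infty$,
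$$H(t)=(\alpha t+O(1))e^{-2\pi t},\qquad H^*(t)=\beta't+\beta+O(te^{-2\pi t}).$$
Now $h(\lambda)=H/P$ and $h(1-\lambda)=H^*/P^*$, with $P^*\to1$. Boundedness forces $\beta'=0$. This proves (i), with $h(1)=\beta$. If $\beta=0$, dividing $H^*$ by $W^*$ gives (ii).

For (iii), subtract a constant so that $h(1)=0$. By the maximum principle, $h$ lies between $0$ and $h(0)$, so we may assume $h\ge0$. Then
$$\Phi(z)=K\Phi(z)\ge\frac1\pi\int_0^1(1-y)^{1/2}\Phi(y)\,dy.$$
The left side tends to $0$ as $z\to1$, by (ii). Hence $\Phi=0$. ∎

Define $g_\nu=\sum_{n\ge0}M^n\sigma_\nu$. Telescoping (9) and using Tonelli's theorem gives
$$\int_1^\infty g_\nu\,m_x(\nu)\,d\nu=\sum_{n\ge0}M^n(Mh_x-h_x)\le2\|h_x\|_\infty.\tag{12}$$
For $|x|=1$, the source term in (9) is at least $c/\phi$ for some $c>0$. Since $\sigma_\nu\le C_\nu/\phi$, it follows from (12) that $g_\nu$ is bounded for every $\nu\in J$.

By Lemma 7, $k_\nu=g_\nu(1)-g_\nu$ is the unique bounded solution of
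$$k_\nu=Mk_\nu-\sigma_\nu,\qquad k_\nu(1)=0.\tag{13}$$
Put $L_\nu(t)=P(t)\,k_\nu(\lambda(t))$.

## 5. Positivity and monotonicity

**Lemma 8.** *For every $\nu\in J$, the function $k_\nu$ is positive and nonincreasing on $(0,1)$, and*
$$L_\nu^*=\frac{\nu^2}{(1-\nu)^2}L_{1-\nu}.$$

*Proof.* Write $k=k_\nu$ and $\Phi=\phi k$.

**Step 1: $k(0)>0$ and $k\le k(0)$.** Suppose $k(0)\le0$. The maximum principle gives $k\le0$, so $\Phi(z)\le-1/|z-\nu|$ by (13). This contradicts Lemma 7(ii). Thus $k(0)>0$, and the maximum principle gives $k\le k(0)$.

**Step 2: a multiplier identity.** Use (10) with $c=1$. By Lemma 7(ii), $(u-1)^{-1}$ and $(u-1)^{-2}$ are $|\omega|$-integrable, and $\Phi(z)=o(1-z)$. Letting $z\uparrow1$, first in $\Phi(z)$ and then in $\Phi(z)/(z-1)$, gives
$$\int\frac{d\omega}{u-1}=\int\frac{d\omega}{(u-1)^2}=0.$$
For real $a$ let $r_a(u)=(u-a)^2/(u-1)^2$. As a function of $u$, the quotient $(r_a(u)-r_a(z))/(u-z)$ is a linear combination of $(u-1)^{-1}$ and $(u-1)^{-2}$. Therefore
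$$r_a(z)\Phi(z)=\int_J\frac{r_a(u)R\Phi(u)}{|z-u|}\,du-\frac{r_a(\nu)}{|z-\nu|}.\tag{14}$$

**Step 3: symmetry.** Define $\Phi^\dagger(1-z)=r_0(z)\Phi(z)$. By (6), $L_\nu^*=W\Phi^\dagger(\lambda)$. We have $r_0(-y/(1-y))=y^2$ and $r_0(1/y)=(1-y)^{-2}$. Substituting in the definition of $R$ gives
$$r_0(u)R\Phi(u)=R\Phi^\dagger(1-u).$$
So (14) with $a=0$ says that $h=\Phi^\dagger/\phi$ solves $h=Mh-r_0(\nu)\sigma_{1-\nu}$. By (8) and Lemma 7(ii), $h$ is bounded and $h(1)=0$. Uniqueness in (13) gives
$$\Phi^\dagger=r_0(\nu)\,\phi\,k_{1-\nu},\tag{15}$$
which is the asserted symmetry.

**Step 4: positivity.** Take $a=\nu$ in (14), which removes the source term. With $\Psi=r_\nu\Phi$,
$$\Psi(z)=\int_J\frac{r_\nu(u)R\Phi(u)}{|z-u|}\,du.\tag{16}$$
Let $v(z)=\sqrt{z(1-z)}\,\Psi(z)$. By (8) and Step 1, $v\to+\infty$ as $z\to0$. Also $\Psi(z)=(z-\nu)^2z^{-2}\Phi^\dagger(1-z)$. So (15), (8) and Step 1 for $1-\nu$ show that $v\to+\infty$ as $z\to1$. Hence $v$ attains its minimum $v_0$ at an interior point $z_0$.

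The measure
$$d\eta_z(u)=\frac{\sqrt{z(1-z)}}{\pi\sqrt{u(u-1)}\,|z-u|}\,du$$
is a probability measure on $J$, by Cauchy's formula for $(z(1-z))^{-1/2}$. Let $y=y(u)\in(0,1)$ be given by $u=-y/(1-y)$ or $u=1/y$. Then (16) becomes
$$v(z)=\int_J\chi(u)\,v(y(u))\,d\eta_z(u),\tag{17}$$
where
$$\chi\Big(\frac1y\Big)=\left(\frac{y(1-\nu y)}{y-\nu}\right)^2,\qquad \chi\Big(\frac{-y}{1-y}\Big)=\left(\frac{(1-y)(y+\nu(1-y))}{y-\nu}\right)^2.$$

We claim $0\le\chi\le1$. Consider the first expression. For $\nu<0$, the claim follows from $y+|\nu|y^2\le y+|\nu|$. For $\nu>1$, it follows from
$$(\nu-y)^2-(1-\nu y)^2=(\nu^2-1)(1-y^2)>0.$$
The second expression is the first with $(y,\nu)$ replaced by $(1-y,1-\nu)$.

If $v_0\le0$, the integrand in (17) is everywhere at least $v_0$, and it is positive on a set of positive measure. At $z=z_0$ this gives $v_0>v_0$, a contradiction. Hence $v>0$, and so $k>0$.

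**Step 5: monotonicity.** Put $w=1/(z-\nu)$, a monotone function of $z\in(0,1)$. Since $\phi=K\phi$,
$$\frac1{\sigma_\nu(z)}=\int_J\frac{R\phi(u)}{|1+(\nu-u)w|}\,du.$$
The denominators do not vanish, so this is strictly convex in $w$. It tends to infinity at both ends, by (8). Hence there is $z_*\in(0,1)$ such that $\sigma_\nu$ increases strictly on $(0,z_*]$ and decreases strictly on $[z_*,1)$.

For each $u\in J$, the function $(1-z)/|z-u|$ decreases on $(0,1)$. By (16), Step 4 and $\phi=K\phi$, both $(1-z)\Psi$ and $(1-z)\phi$ are positive and decreasing. The identity
$$k=\sigma_\nu^2\cdot(1-z)\Psi\cdot(1-z)\phi$$
then shows that $k$ decreases strictly on $[z_*,1]$.

Suppose that
$$D=\max\{k(z_2)-k(z_1):0\le z_1\le z_2\le1\}>0,$$
and take a maximizing pair. Step 1 gives $z_1>0$. The strict decrease on $[z_*,1]$ gives $z_2\le z_*$. Thus $\sigma_\nu(z_2)>\sigma_\nu(z_1)$. By (13) and Lemma 6,
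$$D=\mathbb E\,[k(Y_2)-k(Y_1)]-\big(\sigma_\nu(z_2)-\sigma_\nu(z_1)\big)<D,$$
a contradiction. ∎

**Proof of Proposition 4.** By (9) and (12), the function $h_x+\int g_\nu m_x(\nu)\,d\nu$ is bounded and fixed by $M$. By Lemma 7(iii), it is constant.

For $x\ne0$, (1) gives $H_x^*(\infty)=0$, so $h_x(1^-)=0$. Each $g_\nu$ is nondecreasing by Lemma 8. Monotone convergence as $z\uparrow1$ therefore identifies the constant as $\int g_\nu(1)m_x(\nu)\,d\nu$. Hence
$$H_x=\int_1^\infty L_\nu\,m_x(\nu)\,d\nu,\qquad H_x^*=\int_1^\infty\frac{\nu^2}{(1-\nu)^2}L_{1-\nu}\,m_x(\nu)\,d\nu.$$
For every $\nu\in J$, the quotient $L_\nu/P=k_\nu\circ\lambda$ is positive and nondecreasing in $t$. This proves Proposition 4, and with it Theorem 2. ∎

## 6. Proof of Theorem 1

Both $\theta-1$ and $P$ are $O(t^{-4}e^{-\pi t})$ on $(0,\infty)$. So the sum defining $e$ converges absolutely, $e$ is $C^1$, and
$$2e(\ell)=\int(\theta(\ell^2t)-1)\,d\mu(t),\qquad \ell e'(\ell)=-4\int P(\ell^2t)\,d\mu(t).$$
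We first treat two situations:

- **Free:** $e'(\ell)=0$, and the points are unconstrained.
- **Confined:** $e'(\ell)\le0$, and the $N$ points lie in a cube of volume $N\ell^8$.

Admissibility is invariant under scaling, so in §§6.1–6.3 we take $\ell=1$.

### 6.1 The energy

Let $\Pi=\int P\,d\mu=-e'(1)/4\ge0$. By Theorem 2, $\Gamma_X(t)-\Gamma_X(t_0)$ is nonpositive where $\mu$ is negative and nonnegative where $\mu$ is positive. Therefore
$$\frac{2\mathcal E(X)}{|X|}-2e(1)=\int\Gamma_XP\,d\mu=\Pi\,\Gamma_X(t_0)+\int|\Gamma_X-\Gamma_X(t_0)|\,P\,d|\mu|.\tag{18}$$
In the free case $\Pi=0$, so $\mathcal E(X)\ge|X|e(1)$.

In the confined case we use the standard linear programming argument (compare [CdCI]). Let $C_N$ be the confining cube enlarged by $N^{1/16}$ on each side. Its volume is $N+o(N)$. The Schwartz function $F_{t_0}$ has integral $P(t_0)$ and is positive definite by Proposition 4. Testing it against the measure $\sum_{x\in X_N}\delta_x-1_{C_N}dx$ gives
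$$0\le\sum_{x,y\in X_N}F_{t_0}(x-y)-2NP(t_0)+NP(t_0)+o(N).$$
So the last term of (4) at $t=t_0$ is at least $1-o(1)$, and $\liminf\Gamma_{X_N}(t_0)\ge0$. By (18), $\liminf\mathcal E(X_N)/N\ge e(1)$.

For the upper bound, fix $\ell'<1$ and take $N$ points of $\ell'E_8$ with smallest sup-norm. For large $N$ they fit in a cube of volume $N$, and their energy per particle tends to $e(\ell')$. Let $\ell'\uparrow1$. Thus in both cases the minimal energy per particle tends to $e(1)$.

### 6.2 The distance distribution

Suppose $\mathcal E(X_N)/N\to e(1)$, and put $c_N=\Gamma_{X_N}(t_0)\ge-1$. In both cases the last integral in (18) tends to $0$. The measure $|\mu|$ is not concentrated at $t_0$, and $\Gamma_{X_N}$ is monotone. Hence $\Gamma_{X_N}-c_N\to0$ on some nondegenerate interval $[a,b]\subset(0,\infty)$ with $t_0$ as an endpoint. That is,
$$\Theta_{X_N}=\theta+c_NP+o(1)\quad\text{on }[a,b].$$

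Take any subsequence along which $1/(2+c_N)\to\alpha$ and $c_N/(2+c_N)\to\beta$. On $\operatorname{Re}t\ge a$ we have $|\Theta_{X_N}(t)|\le\Theta_{X_N}(a)$, so the functions $\Theta_{X_N}/(2+c_N)$ are uniformly bounded there. By Vitali's theorem they converge on $\operatorname{Re}t>a$ to $\alpha\theta+\beta P$, which must therefore be bounded.

But $\theta(t+in)=\theta(t)$ and $P(t+in)=(1+in/t)P(t)$ for $n\in\mathbb Z$. So $\beta=0$. It follows that $c_N\to0$ and $\Theta_{X_N}(t)\to\theta(t)$ for all $t>a$. The continuity theorem for Laplace transforms now gives
$$\frac1N\sum_{x\ne y\in X_N}\delta_{|x-y|}\longrightarrow\sum_{v\in E_8\setminus\{0\}}\delta_{|v|}\quad\text{vaguely on }[0,\infty).\tag{19}$$

### 6.3 The local structure

Let $S=\{\sqrt{2n}:n\ge1\}$. By (19), there are $R_N\to\infty$ and $\varepsilon_N\to0$ such that only $o(N)$ pairs have a distance that is at most $R_N$ and not within $\varepsilon_N$ of $S$. Let $B_N$ be the set of points in such pairs. Then $|B_N|=o(N)$. For large $N$, each point outside $B_N$ is at distance at least $1$ from all other points.

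A volume bound now gives the following. If $B_N\subset A_N\subset X_N$ and $|A_N|=o(N)$, then for $r_N\to\infty$ slowly enough, the set $A_N^+$ of points of $X_N$ within $r_N$ of $A_N$ also has size $o(N)$.

If $x_N\in X_N\setminus B_N^+$, the sets $X_N-x_N$ are vaguely precompact. Every limit is a set $Y\ni0$ with all distances in $S$. By polarization, $Y$ generates an even lattice of rank at most $8$, as in [CE, §8]. Its vectors of length $\sqrt2$ form a simply laced root system. By the ADE classification there are at most $240$ of them, with equality only for type $E_8$. In that case the lattice is a copy of $E_8$, because $E_8$ is unimodular.

Call two distinct points *neighbours* if their distance is at most $3/2$. By compactness, for large $N$ every point outside $B_N^+$ has at most $240$ neighbours. By (19), there are $(240+o(1))N$ ordered pairs of neighbours.

Only $o(N)$ of these pairs meet $B_N^+$. Indeed, by separation, $O(|B_N^+|)$ such pairs have a member outside $B_N$. For pairs inside $B_N$, tile space by congruent cubes of diameter $1$, containing $n_j$ points of $B_N$ respectively. The number of these pairs is at most
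$$C\sum n_j^2=C|B_N|+C\sum n_j(n_j-1),$$
which is $o(N)$ by (19).

Hence the set $A_N$ consisting of $B_N^+$ and all points with fewer than $240$ neighbours has size $o(N)$. If $x_N\in X_N\setminus A_N^+$, then every point of a limit $Y$ has $240$ neighbours in $Y$. So $Y$ lies in a copy of $E_8$ and is closed under adding roots. The roots generate $E_8$, so $Y$ is the whole copy. Thus $X_N$ crystallizes on $E_8$.

### 6.4 Conclusion

As $\ell\to0$, we have $\ell^8(\theta(\ell^2t)-1)\to t^{-4}$, with the bound $Ct^{-4}$. Apply Fatou's lemma to $\mu_+$ and dominated convergence to $\mu_-$. Condition 3 then gives $e(\ell)\to+\infty$.

Condition 1 gives $V(r)<0$ for large $r$, so $e(\ell)\to0$ from below as $\ell\to\infty$. Hence $e$ attains its minimum at some $\ell_*$, and the free case proves (a).

The free case applies to every critical point of $e$. A minimizing sequence cannot crystallize on two different scales, so $\ell_*$ is the only critical point. In particular $e'<0$ on $(0,\ell_*)$.

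If $\rho^{-1/8}\le\ell_*$, the confined case proves (b). Otherwise, the nearly optimal configurations of §6.1 for $\ell_*$ fit in the cube, and (b) follows from (a). ∎
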